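# Rationally connected varieties over $\mathbb Q_p^{\rm nr}$ and over the Fargues–Fontaine curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth proper rationally connected variety over a $p$-adic field acquires a rational point over an unramified extension. More generally, the $C_1$ conjecture of Lang, Manin and Kollár holds over every henselian discretely valued field of mixed characteristic with algebraically closed residue field. The proof goes through the Fargues–Fontaine curve. Along the way we prove Fargues's conjecture that the function field of this curve is $C_1$, and the analogue for it of the Graber–Harris–Starr theorem.

## 1. Introduction

Kedlaya's theorem that the Fargues–Fontaine curve is geometrically simply connected [Ke] is one of several results saying that this curve behaves like a complex projective line. We prove the Diophantine form of this analogy and apply it to varieties over $p$-adic fields.

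A field is $C_1$ if every form of degree $d$ in more than $d$ variables over it has a nontrivial zero. The $C_1$ conjecture predicts that every smooth proper separably rationally connected variety over such a field has a rational point; see the survey [Es2]. Throughout, "rationally connected" means geometrically rationally connected.

The conjecture is known over finite fields [Es1]. For $k$ algebraically closed, it is known over function fields of $k$-curves [GHS, dJS] and over $k((t))$ [CT, Théorème 7.5]. The remaining classical $C_1$ fields are Lang's fields of mixed characteristic, such as $\mathbb Q_p^{\rm nr}$; see [Wi, Question 1.13]. The best general results for them have been these:

- Duesler and Knecht [DK] proved the conjecture over $\mathbb Q_p^{\rm nr}$ for $p$ outside a finite set depending on the Hilbert polynomial. Pieropan [Pi] made this set depend only on the dimension.
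- Esnault, Levine and Wittenberg [ELW] proved that the index is a power of $p$, and is $1$ if $p>\dim+1$.

We prove the conjecture for these fields, for all primes and in all dimensions.

**Theorem A.** *Let $K$ be a henselian discretely valued field of characteristic $0$ whose residue field is algebraically closed of characteristic $p>0$. Every smooth proper rationally connected $K$-variety has a $K$-point.*

Now let $X$ be the schematic Fargues–Fontaine curve attached to a finite extension $E/\mathbb Q_p$ and a complete algebraically closed nonarchimedean field of characteristic $p$. Fargues proved that its function field $E(X)$ has trivial Brauer group. He conjectured that $E(X)$ is $C_1$ and that constructible sheaves on $X$ have no cohomology above degree $2$ [Fa, Conjectures 3.10 and 3.9]. Bartling [Ba] proved the prime-to-$p$ part of statement (3) below. The archimedean analogue, for real curves without real points, is treated by other methods in a recent preprint of Wu [Wu].

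**Theorem B.**

1. *The field $E(X)$ is $C_1$.*
2. *Every smooth proper rationally connected variety over $E(X)$ has a rational point.*
3. *The field $E(X)$ has cohomological dimension at most $1$, and $H^i(X_{\rm et},\mathcal F)=0$ for all torsion sheaves $\mathcal F$ and all $i\ge3$.*

**Method.** Spaces of maps from $X$ to a variety are not of finite type over any field, so the usual arguments with Hilbert schemes are unavailable. Our substitute is Theorem 3.1: a section that becomes Zariski dense after extension of the base field is very free. It implies a continuation principle (Theorem 4.2): a homogeneous system that is solvable in degree $m$ for an open set of parameters is solvable in degree $m$ for all parameters. Theorem B follows from this in §5. The degree bound is uniform over the unramified extensions of $E$. Letting their degree tend to infinity gives Theorem A in §6.

The idea of deforming a multisection until it splits comes from [GHS, dJS], and smoothing reducible curves over local fields comes from [Ko2]. In §3 we adapt Miyaoka's slope argument for integrability and the algebraicity arguments of Bogomolov–McQuillan and Bost [BM, Bo]. Lemma 2.3 is an elementary relative of the Jacobian criterion of [FS, §IV.4]. As in [Ke], we study extensions of the base field through points of a nonarchimedean disc.

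## 2. Sections over the curve

### 2.1. Standard facts

Fix a finite extension $E/\mathbb Q_p$ with uniformizer $\pi$ and residue field $\mathbb F_q$. The letters $C,C',C_0,\Omega$ denote algebraically closed extensions of $\overline{\mathbb F}_q$, complete for a nontrivial nonarchimedean absolute value. Embeddings and automorphisms are isometric.

For a perfect $\mathbb F_q$-algebra $R$, put $W_E(R)=W(R)\otimes_{W(\mathbb F_q)}\mathcal O_E$. Let $\varpi\in C$ be a pseudo-uniformizer. Let $B_C$ be the completion of $W_E(\mathcal O_C)[1/\pi,1/[\varpi]]$ for the multiplicative norms
$$\Big|\sum_k[x_k]\pi^k\Big|_\rho=\max_k|x_k|\rho^k\qquad(0<\rho<1).$$
Put $\|\cdot\|=|\cdot|_{|\pi|}$ and
$$P_m(C)=B_C^{\varphi=\pi^m},\qquad X_C=\operatorname{Proj}\bigoplus_{m\ge0}P_m(C).$$
Write $K_C$ for the function field of $X_C$. We use the following facts from [FF]; see also [FS, §II.2] and, for tilting, [Sc].

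**(F1)** $X_C$ is a separated, integral, regular noetherian $E$-scheme of dimension one. Its Picard group is generated by the ample line bundle $\mathcal O(1)$, of degree $1$. We have $H^0(\mathcal O(m))=P_m(C)$ and $P_0(C)=E$. The norm $\|\cdot\|$ defines the topology of $P_m(C)$ and makes it an $E$-Banach space.

**(F2)** A nonzero element of $P_1(C)$ has exactly one zero, which is simple, and every closed point arises in this way. For $m\ge1$, every element of $P_m(C)$ is a product of $m$ elements of $P_1(C)$. The map
$$\ell:\{a\in C:|a|<1\}\to P_1(C),\qquad \ell(a)=\sum_{k\in\mathbb Z}[a^{q^{-k}}]\pi^k$$
is bijective.

**(F3)** Every vector bundle is a direct sum of the stable bundles $\mathcal O(\lambda)$, $\lambda\in\mathbb Q$. Slopes add under tensor product and are unchanged by extension of $C$. We have $H^0(\mathcal O(\lambda))=0$ exactly when $\lambda<0$, and $H^1(\mathcal O(\lambda))=0$ when $\lambda\ge0$.

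**(F4)** The residue field $C_x$ of a closed point $x$ is an untilt of $C$. Tilting is an equivalence between the complete algebraically closed extensions of $C_x$ and those of $C$. Evaluation at $x$ gives continuous maps $\theta_x:P_m(C')\to C'_x$, natural in $C'\supset C$.

We write $\mathcal E>0$ if all slopes of $\mathcal E$ are positive, and similarly for other inequalities. A nonzero coherent quotient of a bundle $\mathcal E>0$ has positive degree.

The morphism $X_{C'}\to X_C$ is flat and surjective. By (F2), its fibre over a closed point is one reduced point. As all residue fields have characteristic zero, it is a regular morphism.

A morphism $X_C\to\mathbb P^N_E$ has *degree* $m$ if it pulls $\mathcal O(1)$ back to $\mathcal O(m)$. The morphisms of degree at most $m$ are those defined by nonzero elements of $P_m(C)^{N+1}$, after removing common factors.

### 2.2. Ultrapowers

Let $\mathcal U$ be an ultrafilter on a set $I$. Limits, the symbols $o$ and $O$, and the words "almost all" refer to $\mathcal U$. For a normed group $M$, let $M^{\mathcal U}$ be the group of bounded families $(x_i)$ modulo those tending to zero. The class of $(x_i)$ is written $\operatorname{ulim}x_i$ and has norm $\lim\|x_i\|$. The field $C^{\mathcal U}$ is complete and algebraically closed, while $E^{\mathcal U}=E$ by local compactness.

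**Lemma 2.1.** *(a) Every extension $C'$ of $C$ embeds over $C$ in some $C^{\mathcal U}$.*

*(b) There are isometric isomorphisms $P_m(C)^{\mathcal U}\cong P_m(C^{\mathcal U})$, compatible with products and with the inclusions of $P_m(C)$. If $\sup|a_i|<1$, then $\operatorname{ulim}\ell(a_i)=\ell(\operatorname{ulim}a_i)$. In particular, $\ell$ is continuous.*

*Proof.* (a) Take a finite tuple $a$ in $\mathcal O_{C'}$, finitely many polynomials $g$ over $C$, and $\epsilon>0$. The $C$-points are dense in a Berkovich polydisc. Hence some tuple $a'$ in $\mathcal O_C$ has $|g(a')|$ within $\epsilon$ of $|g(a)|$ for all these $g$. Use an ultrafilter on the directed set of such data that contains all tails.

(b) The homomorphism $W_E(\mathcal O_C)^I\to W_E(\mathcal O_{C^{\mathcal U}})$ sends $(f_i)$ to an element of norm $\lim\|f_i\|$, by the formula for the norm. Invert $\pi$ and extend by continuity, using the supremum of $\|\cdot\|$ on the source.

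A bounded family in $P_1(C)$ has the form $(\ell(a_i))$ with $\sup|a_i|<1$. The series defining it converges uniformly. So the family lies in the domain of the extended homomorphism and maps to $\ell(\operatorname{ulim}a_i)$. By (F2), this proves the case $m=1$.

A bounded family in $P_m(C)$ is a product of $m$ bounded families in $P_1(C)$, since the norm is multiplicative and the factors can be rescaled by powers of $\pi$. This gives the isometry for all $m$. Factorization over $C^{\mathcal U}$ gives surjectivity. ∎

To *normalize* a nonzero vector is to divide it by an element of $E^\times$ so that its norm lies in $(|\pi|,1]$. A family of normalized vectors has nonzero ultralimit.

### 2.3. Lifting sections

A *section over $C'$* of an $X_C$-scheme $\mathcal Z$ is an $X_C$-morphism $X_{C'}\to\mathcal Z$. We write $\mathcal Z(C')$ for the set of these.

For a tuple $\mathbf m$ of nonnegative integers, let $\mathbb A^{\mathbf m}$ be the total space of $\bigoplus_j\mathcal O(m_j)$ over $X_C$. Then $\mathbb A^{\mathbf m}(C')=\bigoplus_jP_{m_j}(C')$, a Banach space for the maximum norm. Every coherent sheaf on $\mathbb A^{\mathbf m}$ has a finite presentation by sums of line bundles $\mathcal O(-a)$ with $a\ge1$. The matrix entries are polynomials in the coordinates, with coefficients in $\bigoplus_aP_a(C)$. In particular, closed subschemes are defined by finitely many such polynomials.

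**Lemma 2.2.** *Let $z=\operatorname{ulim}z_i$ with $z_i\in\mathbb A^{\mathbf m}(C)$.*

*(a) If $z$ maps the whole curve (respectively, its generic point) into an open subset of $\mathbb A^{\mathbf m}$, so do almost all $z_i$.*

*(b) Let $\mathcal G$ be a vector bundle on a locally closed subscheme through which $z$ and the $z_i$ factor. If $z^*\mathcal G\ge0$, then $z_i^*\mathcal G\ge0$ for almost all $i$.*

*Proof.* (a) Let the polynomials $F_j$ define the complement. If $F_j(z)\ne0$, then $F_j(z_i)\neq0$ for almost all $i$. This proves the assertion about the generic point. If almost all $z_i$ meet the complement, then $F_j(z_i)=t_ig_{ij}$ with $t_i\in P_1(C)$ normalized. The $g_{ij}$ are bounded, so $\operatorname{ulim}t_i$ divides every $F_j(z)$. Thus $z$ meets the complement.

(b) A bundle $\mathcal E$ is $\ge0$ if and only if $\operatorname{Hom}((\Lambda^j\mathcal E)(1),\mathcal O)=0$ for all $j\geq 1$. Extend $(\Lambda^j\mathcal G)(1)$ to a coherent sheaf on $\mathbb A^{\mathbf m}$ and choose a presentation. The relevant Hom space is then the kernel of a polynomial matrix $A(z)$ acting on a sum of spaces $P_a$. Normalized vectors in the kernels of almost all $A(z_i)$ would give a nonzero vector in the kernel of $A(z)$. ∎

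We shall twice use *Ekeland's principle* [Ek]. Let $f\ge0$ be a continuous function on a complete metric space, let $x_0$ be a point, and let $\lambda>0$. Then there is $x$ with $d(x,x_0)\le\lambda$, $f(x)\le f(x_0)$, and
$$f(x')\ge f(x)-\frac{f(x_0)}{\lambda}\,d(x,x')\quad\text{for all }x'.$$

**Lemma 2.3.** *Let $\mathcal A\subset\mathbb A^{\mathbf m}\times_{X_C}\mathbb A^{\mathbf e}$ be a closed subscheme whose ideal is generated by a tuple $F$ of polynomials. The tuple $\mathbf e$ may be empty. Let $(z,y)=\operatorname{ulim}(z_i,y_i)$ lie in $\mathcal A(C^{\mathcal U})$. Suppose that $\mathcal A\to\mathbb A^{\mathbf e}$ is smooth along $(z,y)$ and that its relative tangent bundle pulls back to a bundle $\mathcal T\ge0$. Then for almost all $i$ there are $z_i'\in\mathbb A^{\mathbf m}(C)$ with*
$$F(z_i',y_i)=0,\qquad\|z_i'-z_i\|=O(\|F(z_i,y_i)\|).$$

*Proof.* Let $R$ be a matrix generating the relations among the entries of $F$, so that $RF=0$. The kernel of $R(z,y)$ is the pullback $\mathcal N$ of the normal bundle of $\mathcal A$. Smoothness gives an exact sequence
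$$0\to\mathcal T\to\bigoplus_j\mathcal O(m_j)\xrightarrow{\ J\ }\mathcal N\to0,\qquad J=\partial_zF(z,y).$$
Since $H^1(\mathcal T)=0$, the map $J$ is surjective on global sections.

Put $f_i=\|F(\,\cdot\,,y_i)\|$ and $\epsilon_i=f_i(z_i)$, so that $\epsilon_i\to0$. Let $d_i$ be the minimum of $1$ and the distance from $z_i$ to the zero set of $f_i$. If the lemma fails, then $\epsilon_i>0$ for almost all $i$ and $\epsilon_i/d_i\to0$.

Apply Ekeland's principle with $\lambda=(d_i\epsilon_i)^{1/2}<d_i$. We get points $x_i$ with $\operatorname{ulim}x_i=z$, $0<f_i(x_i)\le\epsilon_i$, and
$$f_i(x')\ge f_i(x_i)-\delta_i\|x'-x_i\|\quad\text{for all }x',\qquad\delta_i\to0.\tag{1}$$
Choose $c_i\in E^\times$ normalizing $F(x_i,y_i)$, and put $\eta=\operatorname{ulim}c_i^{-1}F(x_i,y_i)$. Then $R(z,y)\eta=0$, so $\eta=J\xi$ for some $\xi=\operatorname{ulim}\xi_i$. Since $c_i\to0$, Taylor's formula gives $f_i(x_i-c_i\xi_i)=o(|c_i|)$. This contradicts (1), because $f_i(x_i)>|\pi c_i|$. ∎

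**Cones.** These lemmas also apply to a closed subscheme $\mathcal Z\subset\mathbb P^{N_1}\times\dots\times\mathbb P^{N_k}\times\mathbb A^{\mathbf e}$. The homogeneous coordinates of a section of $\mathcal Z$ form a section of some $\mathbb A^{\mathbf m}$, consisting of $k$ blocks. The open part of $\mathbb A^{\mathbf m}$ where no block vanishes is a $\mathbb G_m^k$-torsor over $\mathbb P^{N_1}\times\dots\times\mathbb P^{N_k}\times X_C$.

The *cone* $\widetilde{\mathcal Z}\subset\mathbb A^{\mathbf m}\times_{X_C}\mathbb A^{\mathbf e}$ is the schematic closure of the preimage of $\mathcal Z$. Along the section, its relative tangent bundle is an extension of that of $\mathcal Z$ by $\mathcal O^k$. Thus the hypotheses of Lemma 2.3 pass from $\mathcal Z$ to $\widetilde{\mathcal Z}$. By Lemma 2.2(a), almost all of the resulting sections of the cone define sections of $\mathcal Z$ with the original degrees.

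## 3. Zariski dense sections are very free

Fix $C\subset C'$. In this section write $X,X',K,K'$ for the corresponding curves and function fields.

A *model* is a regular integral projective $X$-scheme $\mathcal Z$ with a dominant section $s:X'\to\mathcal Z$. Through $s$, we regard its function field $K(\mathcal Z)$ as a subfield of $K'$.

Every section over $C'$ of a projective $X$-scheme factors through a model. Indeed, $X$ is excellent of characteristic zero, so the closure of the image has a projective resolution of singularities [Te]. The section lifts by the valuative criterion.

A model is smooth over $X$ along $s$. To see this, let $x\in X'$. If $x$ lies over a closed point of $X$, a uniformizer there remains a uniformizer at $x$. It is therefore not in the square of the maximal ideal of $\mathcal O_{\mathcal Z,s(x)}$. So in every case the fibre of the flat morphism $\mathcal Z\to X$ is regular at $s(x)$, which suffices in characteristic zero.

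**Theorem 3.1.** *For every model $(\mathcal Z,s)$, we have $s^*T_{\mathcal Z/X}>0$.*

We first show that a tuple not defined over $C$ has many conjugates.

**Lemma 3.2.** *Let $w\in P_k(C')^n\setminus P_k(C)^n$. There is a field $C_0$ between $C$ and $C'$ with $w\in P_k(C_0)^n$ and with the following property. For every $z\in\mathbb A^{\mathbf m}(C_0)$ and every $\epsilon>0$, the orbit of $w$ under the group*
$$\{\sigma\in\operatorname{Aut}(C_0/C):\|\sigma z-z\|\le\epsilon\}$$
*is not totally bounded.*

*Proof.* Necessarily $k\ge1$. Choose distinct closed points $x_1,\dots,x_k$ of $X$, cut out by $t_1,\dots,t_k\in P_1(C)$. Over any extension of $C$, evaluation of $P_k$ at these points is surjective, with kernel $Et_1\cdots t_k$, because $H^1(\mathcal O)=0$. Hence $w$ is defined over an intermediate field as soon as all the values $\theta_{x_a}(w_j)$ lie in the corresponding untilts of that field.

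Adjoin these values one at a time, each time taking the completed algebraic closure and tilting. Let $C_0$ be the final field. Consider the last step at which the field grows. It gives a point $x$ and a value $b=\theta_x(w_j)$ such that $(C_0)_x$ is the completed algebraic closure of $M(b)$. Here $M\supset C_x$ is complete and algebraically closed, and $b\notin M$.

For $\beta\in M$ with $|\beta|<\operatorname{dist}(b,M)$, the substitution $b\mapsto b+\beta$ defines an isometric automorphism of $H=\widehat{M(b)}$. These automorphisms tend pointwise to the identity as $\beta\to0$.

For all small $\beta$, they have extensions to $(C_0)_x$ that move a given finite set as little as we please. Indeed, approximate that set inside a finite extension $H(\alpha)$. By continuity of roots, send $\alpha$ to a nearby root of the transformed minimal polynomial. Then extend to the algebraic closure and complete.

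Tilting gives automorphisms $\sigma_\beta$ of $C_0/C$ that move any given finite set as little as we please. By (F2) and the continuity of $\ell$, we can arrange $\|\sigma_\beta z-z\|\le\epsilon$ for all small $\beta$. Finally, $\theta_x(\sigma_\beta w_j)=b+\beta$, and no ball in $M$ is totally bounded. ∎

*Proof of Theorem 3.1.* Put $\mathcal T=s^*T_{\mathcal Z/X}$. Let $\mathcal F\subset\mathcal T$ be the subbundle with $\mathcal F>0$ and $\mathcal T/\mathcal F\le0$. We will show that, on a suitable model, $\mathcal F$ is tangent to a fibration, and then that the base of the fibration is a point.

**Step 1. Choice of the model.** A morphism of models $\mathcal Z_1\to\mathcal Z$, compatible with the sections, induces a generically surjective map $\mathcal T_1\to\mathcal T$. So the theorem for $\mathcal Z_1$ implies the theorem for $\mathcal Z$.

Call the morphism *rigid* if $H^0(\mathcal T_1)\to H^0(\mathcal T)$ is injective. Birational morphisms and composites of rigid morphisms are rigid. For a rigid morphism, the kernel of the induced map $\mathcal F_1\to\mathcal F$ has negative degree unless it is zero. The cokernel has positive degree unless it is zero. Thus $\deg\mathcal F_1\le\deg\mathcal F$, with equality only if the map is an isomorphism.

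Replace $\mathcal Z$ by a model rigid over it for which this degree is minimal. Then every rigid morphism to $\mathcal Z$ induces an isomorphism $\mathcal F_1\cong\mathcal F$. Put $r=\operatorname{rank}\mathcal F$.

**Step 2. A foliation.** Put $\mathcal Z_0=\mathcal Z$. Given $\mathcal Z_i$, the subbundle $\mathcal F\subset\mathcal T_i$ defines a section of the Grassmannian of rank $r$ quotients of $\Omega_{\mathcal Z_i/X}$. Let $(\mathcal Z_{i+1},s_{i+1})$ be a resolution of the closure of its image. The kernel of $\mathcal T_{i+1}\to\mathcal T_i$ embeds in
$$\mathcal Hom(\mathcal F,\mathcal T_i/\mathcal F)<0.$$
So $\mathcal Z_{i+1}\to\mathcal Z_i$ is rigid, and the construction continues with the same $\mathcal F$.

Put $L=\bigcup_iK(\mathcal Z_i)\subset K'$. For a closed point $x\in X'$, put
$$R_x=\bigcup_i\mathcal O_{\mathcal Z_i,s_i(x)}\subset\mathcal O_{X',x}.$$
Elements of the generic fibre $\mathcal F_{K'}$ act compatibly at all levels, hence act as $K$-derivations $L\to K'$.

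Since $\mathcal F$ is a subbundle of $\mathcal T$, there are $\tau_1,\dots,\tau_r\in\mathcal O_{\mathcal Z,s(x)}$ and a basis $D_1,\dots,D_r$ of the stalk $\mathcal F_x$ with $D_a\tau_b=\delta_{ab}$. *We claim that the $D_a$ preserve $R_x$ and commute.*

Let $f\in\mathcal O_{\mathcal Z_i,s_i(x)}$. The $d\tau_a$ form a basis of the tautological quotient at $s_{i+1}(x)$. In that quotient, write $df=\sum f_a\,d\tau_a$ with $f_a\in\mathcal O_{\mathcal Z_{i+1},s_{i+1}(x)}$. Pulling back along the section gives $D_af=f_a$. So $D_a$ preserves $R_x$, and hence $L$.

It follows that $\mathfrak f=\bigoplus_aLD_a$ is the set of all elements of $\mathcal F_{K'}$ that preserve $L$. In particular, it does not depend on $x$. For each $i$, the Lie bracket followed by restriction to $K(\mathcal Z_i)$ gives an $L$-linear map
$$\Lambda^2\mathfrak f\to(\mathcal T_i/\mathcal F)_{K'}.$$
Its $K'$-linear extension is regular at every $x$, since $[D_a,D_b]$ preserves $R_x$. It is thus a map $\Lambda^2\mathcal F\to\mathcal T_i/\mathcal F$, and it vanishes for slope reasons. Therefore $[D_a,D_b]$ agrees on $K(\mathcal Z_i)$ with a linear combination of the $D_c$. As it kills every $\tau_c$, it is zero. This proves the claim.

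**Step 3. The foliation is a fibration.** Let $L_0\subset L$ be the field of elements killed by $\mathfrak f$. We show that
$$\operatorname{trdeg}\big(L_0K(\mathcal Z)/L_0\big)\le r.\tag{2}$$
This is clear if $r=0$. Otherwise let $\mu>0$ be the smallest slope of $\mathcal F$. Embed $\mathcal Z$ in $\mathbb P^N_X$, with coordinates $z_0,\dots,z_N$, and let $m$ be the degree of $s$.

Let $\mathcal E$ be the trivial bundle on $X'$ with basis the monomials $z^\alpha$ of degree $n$. Choose a coordinate $z_b$ that is nonzero on $\mathcal Z$. For $c=(c_\alpha)\in\mathcal E_{K'}$ and a product $\Delta$ of elements of $\mathfrak f$, put
$$\langle c,\Delta\rangle=\sum_\alpha c_\alpha\,\Delta(z^\alpha/z_b^n).$$
Let $\mathcal E^j\subset\mathcal E$ be the subbundle on which this vanishes for all products of fewer than $j$ factors, including the empty product when $j\geq1$.

Let $c\in\mathcal E^j_{K'}$ and let $\Delta$ have $j$ factors. By the Leibniz rule, $\langle c,\Delta\rangle z_b^n$ is symmetric and $L$-multilinear in these factors. Neither this expression nor $\mathcal E^j$ depends on $b$. At a closed point $x$, compute with a coordinate $z_b$ that is nonzero at $s(x)$ and with the basis $D_a$ of Step 2. Since the $D_a$ preserve $R_x$, we obtain an injective map of sheaves
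$$\mathcal E^j/\mathcal E^{j+1}\hookrightarrow(\operatorname{Sym}^j\mathcal F)^\vee(nm).$$

The target has slopes at most $nm-j\mu$. Let $e_j$ be the rank of the source, and put $\mathcal E^\infty=\bigcap_j\mathcal E^j$. The quotient $\mathcal E/\mathcal E^\infty$ of a trivial bundle has nonnegative degree, so
$$\sum_je_j(nm-j\mu)\ge0.$$
The indices $j\le2nm/\mu$ therefore account for at least half of $\sum e_j$. Since $e_j\le\binom{j+r-1}{r-1}$, the rank of $\mathcal E/\mathcal E^\infty$ is $O(n^r)$ as $n\to\infty$.

The space $\mathcal E^\infty_{K'}$ is defined by linear equations over $L$. Their solution space over $L$ is stable under the coordinatewise action of the $D_a$. So its reduced echelon basis has entries in $L_0$. It follows that the rank of $\mathcal E/\mathcal E^\infty$ is the dimension of the $L_0$-span of the $z^\alpha/z_b^n$. This proves (2).

The elements $\tau_1,\dots,\tau_r$ are algebraically independent over $L_0$, as one sees by differentiating a relation of least degree. By (2), there are $u_1,\dots,u_l\in L_0$ such that $L_1=K(\mathcal Z)(u)$ is algebraic over $K(u,\tau)$. The $D_a$ preserve $K(u,\tau)$, hence also $L_1$. Now $K(\mathcal Z_{i+1})$ is generated over $K(\mathcal Z_i)$ by the $D_af$ with $f\in K(\mathcal Z_i)$. By induction, $L=L_1$. In particular, $L=K(\mathcal Z_i)$ for large $i$.

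Replace $\mathcal Z$ by a model, birational over such a $\mathcal Z_i$, on which
$$\psi=(1:u_1:\dots:u_l):\mathcal Z\to\mathbb P^l_X$$
is a morphism. The new model is rigid over the old one, so Step 2 applies to it as well. Moreover,
$$\mathcal F=\ker\big(d\psi:\mathcal T\to(\psi s)^*T_{\mathbb P^l}\big),$$
because both sides are subbundles of rank $r$ and one contains the other.

Let $w\in P_k(C')^{l+1}$ be homogeneous coordinates of $\psi s$ without common zero. If $w$ is defined over $C$, then all $u_j$ lie in $K$. In that case $d\psi=0$ and $\mathcal T=\mathcal F$, as required.

Assume from now on that $w$ is not defined over $C$. We will reach a contradiction. Take $C_0$ from Lemma 3.2, and put $X_0=X_{C_0}$.

**Step 4. The leaf through $s$.** Let $\mathcal Y\subset\mathcal Z\times_XX_0$ be the fibre of $\psi$ over the section $w$. The section $s$ factors through $\mathcal Y$. By generic smoothness of $\psi$ over its image, $\mathcal Y\to X_0$ is smooth of relative dimension $r$ at the image of the generic point of $X'$.

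Let $\mathcal V$ be the normalization of the irreducible component of $\mathcal Y$ through that point. Let $\nu:\mathcal V\to\mathcal Z$ be the natural map, and let $v\in\mathcal V(C')$ be the lift of $s$. We claim:

**(i)** $\mathcal V/X_0$ is smooth along $v$, $\mathcal Z/X$ is smooth along $\nu v$, and $d\nu$ identifies $v^*T_{\mathcal V/X_0}$ with the kernel of $d\psi$ on $(\nu v)^*T_{\mathcal Z/X}$.

**(ii)** $v^*T_{\mathcal V/X_0}\ge0$, and the cokernel $\mathcal N$ of $d\nu$ along $v$ is $\le0$.

Since $\ker d\psi=\mathcal F$, it suffices to prove (i). Fix a closed point $x\in X'$ and put $A=\mathcal O_{X',x}$. Step 2 gives a ring homomorphism
$$R_x\to A[[T_1,\dots,T_r]],\qquad f\mapsto\sum_{J\in\mathbb N^r}(D^Jf)\,T^J/J!.$$
It defines a morphism $\operatorname{Spec}A[[T]]\to\mathcal Z\times_XX_0$. This factors through $\mathcal Y$, because the $D_a$ kill $K(u)$. Its generic point maps to the smooth locus of our component. Since $A[[T]]$ is normal and $\mathcal V\to\mathcal Y$ is finite, the morphism lifts to $\mathcal V$. Hence it lifts to $\mathcal V'=\mathcal V\times_{X_0}X'$.

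The scheme $\mathcal V'$ is normal, because $X'\to X_0$ is regular. It is also excellent. So its completed local ring $S$ at $v(x)$ is a domain, of dimension at most $r+1$. The map $S\to\widehat A[[T]]$ is surjective, since it sends $\tau_a\otimes1-1\otimes\tau_a$ to $T_a$. It is therefore an isomorphism. Thus $\mathcal V'/X'$ is smooth at $v(x)$, and $d\nu$ sends $\partial/\partial T_a$ to $D_a$. This proves (i).

*There is a section of $\mathcal V$ over $C_0$ that satisfies (i) and (ii).* To see this, embed $C'$ in an ultrapower of $C_0$. By Lemma 2.3, applied to a cone, $v$ is an ultralimit of sections over $C_0$.

Condition (i) says that the section lies in the open set where the smoothness conditions hold and $d\nu$ is fibrewise injective, and that its generic point lies in the open set where $d\psi$ is fibrewise injective on the cokernel. So Lemma 2.2(a) gives (i) for almost all of these sections. Lemma 2.2(b), applied to the tangent bundle and to the dual of the cokernel, gives (ii).

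From now on $v$ denotes such a section over $C_0$. The section $\nu v$ need not be dominant, but it still lies over $w$.

**Step 5. The leaf has too few conjugates.** Embed $\mathcal Z$ in $\mathbb P^N\times\mathbb P^l\times X$, using $\psi$ for the second factor. Embed $\mathcal V$ in $\mathbb P^M\times\mathbb P^N\times X_0$, using $\nu$ for the second factor. Let $\tilde v=(y,z)$ be homogeneous coordinates of $v$. We get a map of cones
$$\tilde\nu:\widetilde{\mathcal V}\to\widetilde{\mathcal Z},\qquad(y',z')\mapsto(z',w).$$

Let $\widetilde{\mathcal T}$ be the tangent bundle of $\widetilde{\mathcal Z}$ along $(z,w)$. Let $\mathcal I\subset\mathcal O(k)^{l+1}$ be its image under projection to the $w$-coordinates. By (i), $\mathcal I$ is an extension of $\mathcal N$ by $\mathcal O\cdot w$. So $\mathcal I\le0$, and
$$\Lambda=H^0(X_0,\mathcal I)$$
is a *finite-dimensional* $E$-vector space, unchanged by extension of $C_0$.

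Also by (i), the tangent bundle of $\widetilde{\mathcal V}$ along $\tilde v$ surjects onto $\ker(\widetilde{\mathcal T}\to\mathcal I)$, with kernel $\mathcal O\cdot(y,0)$. Since $H^1(\mathcal O)=0$, this map is surjective on global sections over every extension of $C_0$.

*We claim that for some $\epsilon>0$, every $(z',w')\in\widetilde{\mathcal Z}(C_0)$ within $\epsilon$ of $(z,w)$ satisfies*
$$\operatorname{dist}(w'-w,\Lambda)\le\tfrac12\|w'-w\|.\tag{3}$$

Otherwise, take a sequence of counterexamples $\zeta_i=(z_i,w_i)$ converging to $(z,w)$, and a nonprincipal ultrafilter on $\mathbb N$. Consider the function $f_i=\|\zeta_i-\tilde\nu(\cdot)\|$ on the complete metric space $\widetilde{\mathcal V}(C_0)$. It has no zero, since $w_i\ne w$, but $f_i(\tilde v)\to0$. Ekeland's principle with $\lambda=f_i(\tilde v)^{1/2}$ gives $v_i\to\tilde v$ with $f_i(v_i)\to0$ and
$$f_i(v')\ge f_i(v_i)-\delta_i\|v'-v_i\|\quad\text{for all }v'\in\widetilde{\mathcal V}(C_0),\qquad\delta_i\to0.\tag{4}$$

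Choose $c_i\in E^\times$ normalizing $\zeta_i-\tilde\nu(v_i)$, and put
$$(\dot z,\dot w)=\operatorname{ulim}c_i^{-1}\big(\zeta_i-\tilde\nu(v_i)\big).$$
Both $\zeta_i$ and $\tilde\nu(v_i)$ satisfy the equations of $\widetilde{\mathcal Z}$ and converge to $(z,w)$. By Taylor's formula, $(\dot z,\dot w)$ is a global section of $\widetilde{\mathcal T}$ over $C_0^{\mathcal U}$. Hence $\dot w=\operatorname{ulim}c_i^{-1}(w_i-w)$ lies in $\Lambda$. As (3) fails for every $w_i$, this forces $\dot w=0$.

So $(\dot z,0)$ is the image of a tangent vector $\operatorname{ulim}\xi_i$ of $\widetilde{\mathcal V}$ along $\tilde v$. The points $v_i+c_i\xi_i$ satisfy the equations of $\widetilde{\mathcal V}$ up to $o(|c_i|)$. By Lemma 2.3, they lie within $o(|c_i|)$ of points $v_i'\in\widetilde{\mathcal V}(C_0)$. Then $f_i(v_i')=o(|c_i|)$ and $\|v_i'-v_i\|=O(|c_i|)$. This contradicts (4) and proves the claim.

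Let $G$ be the group of $\sigma\in\operatorname{Aut}(C_0/C)$ that move $(z,w)$ by at most $\epsilon$. Since $\widetilde{\mathcal Z}$ is defined over $X$, inequality (3) holds for all $w'\in Gw$. For $\rho>0$, the points of $Gw$ within $\rho$ of $w$ therefore lie within $\rho/2$ of the compact set
$$w+\{\lambda\in\Lambda:\|\lambda\|\le\rho\}.$$
Thus, in the ultrametric space $Gw$, the closed ball of radius $\rho$ about $w$ is a finite union of closed balls of radius $\rho/2$. The group $G$ acts transitively by isometries, so the same holds about every point. Hence the bounded set $Gw$ is totally bounded. This contradicts Lemma 3.2. ∎

## 4. The continuation principle

**Corollary 4.1.** *If a closed subscheme of $\mathbb P^N\times X_C$ has a section of degree $m$ over some $C'\supset C$, then it has one over $C$. Moreover, $K_C$ is algebraically closed in $K_{C'}$.*

*Proof.* Factor the section through a model, and embed the model in $\mathbb P^M\times\mathbb P^N\times X_C$ compatibly with its map to $\mathbb P^N$. Embed $C'$ in an ultrapower of $C$. By Theorem 3.1, Lemma 2.3 applies to the cone and gives the required section.

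For $f\in K_{C'}$ algebraic over $K_C$, apply this to the closure of $(1:f)$ in $\mathbb P^1\times X_C$. The minimal polynomial of $f$ then has a root in $K_C$. ∎

Let $\mathcal Z\subset\mathbb P^N\times\mathbb A^{\mathbf e}$ be a closed subscheme, and fix $m\ge0$. Call $y\in\mathbb A^{\mathbf e}(C')$ *liftable* if it lifts to a section of $\mathcal Z$ over $C'$ whose degree in $\mathbb P^N$ is at most $m$. Equivalently, the equations $F(z,y)=0$ of $\mathcal Z$, which are homogeneous in $z$, have a nonzero solution $z\in P_m(C')^{N+1}$.

**Theorem 4.2.** *Suppose that all entries of $\mathbf e$ are positive. If the liftable sections contain a nonempty open subset of the Banach space $\mathbb A^{\mathbf e}(C)$, then every element of $\mathbb A^{\mathbf e}(C)$ is liftable.*

*Proof.* First let $\mathbf e=(1)$. After a translation, we may assume that all sections near $0$ are liftable.

Let $\mathbb D$ be the Berkovich open unit disc over $C$. An element $a\in C'$ with $|a|<1$ defines a point of $\mathbb D$ and a section $\ell(a)$. Apply Corollary 4.1 over the completed algebraic closure of $C(a)$. It shows that liftability of $\ell(a)$ depends only on the point of $\mathbb D$. Let $S\subset\mathbb D$ be the set of points for which it holds.

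Suppose that points $x_i\in\mathbb D$ converge to $x\in\mathbb D$ along an ultrafilter. Represent them by elements $a_i$ of a single field $\Omega$; we may assume $\sup|a_i|<1$. Then $a=\operatorname{ulim}a_i\in\Omega^{\mathcal U}$ represents $x$, and $\ell(a)=\operatorname{ulim}\ell(a_i)$.

*If all $x_i$ lie in $S$, so does $x$.* Indeed, the ultralimit of normalized solutions is a nonzero solution. Thus $S$ is closed.

*If $x\in S$ is not a $C$-point, then almost all $x_i$ lie in $S$.* Let $\overline{\mathbb A}$ be the $\mathbb P^1$-bundle over $X_C$ compactifying $\mathbb A^{(1)}$. Choose a lift of $y=\ell(a)$ of degree at most $m$. Let $(\mathcal Z_1,s)$ be a model over $X_C$ resolving the closure of its image in $\mathbb P^N\times\overline{\mathbb A}$.

For $0\ne t\in P_1(C)$, the function $y/t$ is transcendental over $K_C$. Otherwise it would lie in $K_C$, by Corollary 4.1. Then $y$ would be a rational section of $\mathcal O(1)$ on $X_C$ without poles, giving $a\in C$.

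So $\mathcal Z_1\to\overline{\mathbb A}$ is dominant, and its differential
$$\mathcal T=s^*T_{\mathcal Z_1/X_C}\to\mathcal O(1)$$
is nonzero. By Theorem 3.1, $\mathcal T>0$. The image therefore has degree at least $1$, so the differential is surjective. Hence $\mathcal Z_1\to\overline{\mathbb A}$ is smooth along $s$.

The kernel of the differential is $\ge0$. Indeed, a quotient of the kernel of degree at most $-1$ would give, by pushout, a nonzero quotient of $\mathcal T$ of degree at most $0$.

Embed $\mathcal Z_1$ in $\mathbb P^M\times\mathbb P^N\times\overline{\mathbb A}$, and take the cone of the part above $\mathbb A^{(1)}$. Lemma 2.3, applied over $\Omega$ with $y_i=\ell(a_i)$, shows that almost all $\ell(a_i)$ are liftable. This proves the assertion.

Let $\mathbb H\subset\mathbb D$ be the complement of the $C$-points. It is dense, and it is path connected by the paths along which the radius increases. We have shown that $S\cap\mathbb H$ is open and closed in $\mathbb H$. It is nonempty, because the closed set $S$ contains all $C$-points of a small disc and hence its Gauss point. So $S\supset\mathbb H$, and $S=\mathbb D$.

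For general $\mathbf e$, let $y$ be an interior point of the liftable set and let $h\in\bigoplus_jP_{e_j-1}(C)$. Pull $\mathcal Z$ back along the map $\mathbb A^{(1)}\to\mathbb A^{\mathbf e}$ given by $u\mapsto y+uh$. The first case shows that $y+uh$ is liftable for all $u\in P_1(C)$. Hence the interior of the liftable set is stable under translation by all elements $uh$. By (F2), these generate the group $\mathbb A^{\mathbf e}(C)$. ∎

Let $\Pi$ be a product of projective spaces over $E$, and let $W\to\Pi$ be a morphism of finite type. A *good curve* is an $E$-morphism $\gamma:\mathbb P^1\to W$ such that:

- $W\to\Pi$ is smooth along $\gamma$;
- $\gamma^*T_{W/\Pi}$ is globally generated;
- the projection of $\gamma$ to each factor of $\Pi$ is nonconstant.

**Corollary 4.3.** *Let $W\subset\mathbb P^N\times\Pi$ be a closed subscheme containing a good curve of degree $m$ in $\mathbb P^N$. Let $a\ge1$. Every $E$-morphism $X_C\to\Pi$ of degree at most $a$ in each factor lifts to $W$, with degree at most $am$ in $\mathbb P^N$.*

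*Proof.* Compose the good curve with a morphism $X_C\to\mathbb P^1$ of degree $a$. Let $y_0\in\mathbb A^{\mathbf e}(C)$ be homogeneous coordinates of the resulting map to $\Pi$. All entries of $\mathbf e$ are at least $a$.

The multihomogeneous equations of $W$ define $\mathcal Z\subset\mathbb P^N\times\mathbb A^{\mathbf e}$. Near the image of $y_0$, this is a base change of $W$. So $y_0$ has a lift of degree $am$ along which $\mathcal Z\to\mathbb A^{\mathbf e}$ is smooth, with relative tangent bundle $\ge0$.

By Lemma 2.3, every sequence converging to $y_0$ contains a section that is liftable in degree at most $am$. Thus $y_0$ is an interior point of the liftable set. By Theorem 4.2, every $y$ is liftable. Every morphism as in the statement is represented by some $y$ with nonzero blocks. ∎

## 5. Good curves and the proof of Theorem B

*Proof of Theorem B(1).* It suffices to treat forms of degree $d$ in $d+1$ variables. Let $\Pi$ be the projective space of such forms, and let $W\subset\mathbb P^d\times\Pi$ be the universal hypersurface. Send $(x_0:x_1)\in\mathbb P^1$ to the point $(x_0:x_1:0:\dots:0)$ together with the form
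$$(x_1Z_0-x_0Z_1)Z_0^{d-1}+\sum_{j=2}^dx_1Z_0^{d-j}Z_1^{j-1}Z_j.$$
The form vanishes at this point. Its partial derivatives there are, up to sign and order, the $d+1$ monomials of degree $d$ in $x_0,x_1$. They define a surjection $\mathcal O(1)^{d+1}\to\mathcal O(d+1)$ on $\mathbb P^1$ with kernel $\mathcal O^d$. The relative tangent bundle is a quotient of this kernel, so the curve is good.

Every $K_C$-point of $\Pi$ extends to a morphism from $X_C$. By Corollary 4.3, it lifts to $W$. ∎

*Proof of Theorem B(3).* A $C_1$ field has cohomological dimension at most $1$ [Se, §II.3]. Let $j$ be the inclusion of the generic point of $X_C$. The closed points have algebraically closed residue fields of characteristic zero. So the cone of $\mathcal F\to Rj_*j^*\mathcal F$ has cohomology sheaves only in degrees $-1,0,1$, and these are sums of acyclic skyscraper sheaves. Hence $H^i(X_C,\mathcal F)$ injects into $H^i(K_C,j^*\mathcal F)=0$ for $i\ge3$. ∎

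For rationally connected varieties, we construct good curves by smoothing a grid of lines.

Let $g:W\to\mathbb P^n$ be a smooth quasi-projective morphism over $E$. Regard $\mathbb P^d$ as the space of effective divisors of degree $d$ on $\mathbb P^1$. Let
$$W^{[d]}\to\mathbb P^n\times\mathbb P^d$$
be the scheme whose fibre over $(b,D)$ is $\operatorname{Mor}(D,W_b)$. It is a Weil restriction along the universal divisor. It is smooth over the base, and it is quasi-projective, being open in a Hilbert scheme. Its relative tangent space at $f$ is $H^0(D,f^*T_g)$.

Over the open set where $g$ is proper and $D$ is reduced, $W^{[d]}$ is proper, since it is étale locally a $d$-fold fibre power of $W$. A projective compactification $\overline{W^{[d]}}$ over $\mathbb P^n\times\mathbb P^d$ therefore adds no points above that open set.

**Proposition 5.1.** *Let $\lambda\subset\mathbb P^n$ be a line over $E$ above which the general fibre of $g$ is projective and rationally connected. Suppose that $g$ has a section $\phi$ over $\lambda_{\overline E}$ with $\phi^*T_g$ globally generated. Then, for some $d\geq1$, the scheme $W^{[d]}$ contains a good curve over $E$.*

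*Proof.* We use the standard deformation theory of morphisms from curves [Ko1, Chapter II]. Let $\phi$ be defined over an extension $E'/E$ of degree $d$. Choose a closed point $D\subset\mathbb P^1_E$ with residue field $E'$. We view $\phi$ as an $E$-morphism $\lambda\times D\to W$.

Let $S$ be the scheme of pairs $(x,\rho)$ with $x\in\lambda$ and $\rho:\mathbb P^1\to W_x$, subject to
$$\rho|_D=\phi(x,\cdot),\qquad H^1(\mathbb P^1,\rho^*T_g(-D))=0.$$
It is smooth over $\lambda$.

We may assume that $S$ is nonempty. To see this, choose $x_0\in\lambda(E)$ with $W_{x_0}$ projective and rationally connected. Over $\overline E$, a degree $d$ cover of a very free curve in $W_{x_0}$ satisfies the vanishing condition. At such curves, restriction to $D$ is a smooth morphism. Their restrictions therefore fill a nonempty Zariski open subset $U$ of the smooth, geometrically irreducible variety $\operatorname{Mor}(D,W_{x_0})$.

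On the other hand, $H^1(\phi^*T_g(-x_0))=0$. So the values at $x_0$ of small deformations of $\phi$ over $E'$ fill a $p$-adic open subset of
$$W_{x_0}(E')=\operatorname{Mor}(D,W_{x_0})(E).$$
This subset is Zariski dense, so it meets $U$. Global generation persists under small deformations, and we replace $\phi$ accordingly.

Choose a finite extension $E''/E$, of degree $e$, with $S(E'')\neq\emptyset$. The image of $S(E'')$ in $\lambda(E'')$ is open, so it contains a point generating $E''$ over $E$. We obtain a closed point $D'\subset\lambda$ of degree $e$ and a morphism $\rho:D'\times\mathbb P^1\to W$. The maps $\phi$ and $\rho$ glue to a $\lambda$-morphism
$$f_0:Y_0=(\lambda\times D)\cup(D'\times\mathbb P^1)\to W.$$

Let $\mathcal M$ be $f_0^*T_g$ or its twist by $\mathcal O_\lambda(-1)$. The exact sequence
$$0\to\mathcal M|_{D'\times\mathbb P^1}(-D'\times D)\to\mathcal M\to\mathcal M|_{\lambda\times D}\to0$$
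shows that $H^1(Y_0,\mathcal M)=0$.

Consider the space of pairs $(Y,f)$, where $Y\subset\lambda\times\mathbb P^1$ has bidegree $(e,d)$ and $f:Y\to W$ is a morphism over $\lambda$. By this vanishing, it is smooth over $|\mathcal O(e,d)|$ at $(Y_0,f_0)$. The implicit function theorem over $E$ and semicontinuity give an $E$-point $(Y,f)$ such that $Y$ contains no fibre of $\mathrm{pr}_1$ and
$$H^1\big(Y,f^*T_g\otimes\mathrm{pr}_1^*\mathcal O(-1)\big)=0.$$

This pair defines a morphism $\gamma:\lambda\to W^{[d]}$, of degrees $1$ and $e$ in the two factors of the base. The relative tangent bundle pulls back to $\mathrm{pr}_{1*}f^*T_g$, which is globally generated by the last vanishing. ∎

*Proof of Theorem B(2).* By Chow's lemma and resolution, we may assume that the variety is projective. It descends to a finitely generated subfield of $K_C$ that is finite over some $E(x_1,\dots,x_n)$, with the $x_j$ algebraically independent and $n\ge1$. A $K_C$-point of its Weil restriction to this rational field gives a $K_C$-point of the original variety.

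So we may assume that the variety is the pullback, along a dominant morphism $\sigma:X_C\to\mathbb P^n$, of the generic fibre of a morphism $\bar g:\overline W\to\mathbb P^n$. Here $\overline W$ is smooth and projective over $E$, and the generic fibre is rationally connected. Let $W$ be the smooth locus of $\bar g$.

Choose a general line $\lambda$ over $E$, so that $\bar g$ is transverse to it. By [GHS], a projective family over a curve, over an algebraically closed field of characteristic zero, has a section if its general fibre is rationally connected. By [Ko1, IV.6.10], there are then sections through every point of a general fibre. A section through a very general point has globally generated normal bundle. We thus get such a section over $\lambda_{\overline E}$. By transversality, it lies in $W$.

Apply Proposition 5.1. Let $D_0\in\mathbb P^d(E)$ be a sum of $d$ distinct rational points. By Corollary 4.3, the morphism $(\sigma,D_0)$ lifts to $\overline{W^{[d]}}$. At the generic point, the lift lies in $W^{[d]}$. It is a $d$-tuple of $K_C$-points of the given variety. ∎

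## 6. Proof of Theorem A

Fix $C$. Let $E_n$ be the unramified extension of $E$ of degree $n$, and let $X_n$ be the Fargues–Fontaine curve attached to $E_n$ and $C$. These curves share the same ring $B_C$ and uniformizer $\pi$. For $X_n$, the Frobenius is $\varphi^n$ and the number $q$ is replaced by $Q=q^n$.

**Proposition 6.1.** *Let $Y\subset\mathbb P^N_E$ be a closed subscheme and let $m\ge1$. Suppose that for every $n$ there is an $E$-morphism $X_n\to Y$ of degree at most $m$. Then $Y(E^{\rm nr})\ne\emptyset$.*

*Proof.* Choose homogeneous equations $F$ of $Y$ with coefficients in $\mathcal O_E$. For each $n$, there is a nonzero solution $z\in(B_C^{\varphi^n=\pi^m})^{N+1}$. By (F2), each nonzero coordinate has the form
$$z_b=\pi^{k_b}\prod_{j=1}^m\ell_n(a_{bj}),\qquad\ell_n(a)=\sum_{k\in\mathbb Z}[a^{Q^{-k}}]\pi^k.$$
Since $\ell_n(a^Q)=\pi\ell_n(a)$, we may replace any $a_{bj}$ by $a_{bj}^{Q^{\pm1}}$ if we adjust $k_b$.

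Put $M=m(N+1)$. There are at most $M$ numbers $\log(-\log|a_{bj}|)$. They leave a gap of length at least $(\log Q)/M$ in the circle $\mathbb R/(\log Q)\mathbb Z$. We can therefore choose the $a_{bj}$, and a positive multiple $v_n$ of $-\log|\cdot|$, so that
$$Q^{1/M-1}\le v_n(a_{bj})\le1\quad\text{for all }b,j.$$
After scaling $z$, we may also assume $\min k_b=0$.

Put $\lambda=Q^{1/(2M)}$. Consider the Gauss valuation on $B_C$ given by
$$\omega\Big(\sum_k[x_k]\pi^k\Big)=\min_k\big(v_n(x_k)+k\lambda\big).$$
Let $\ell_n^+(a)\in W_E(\mathcal O_C)$ be the part of the series $\ell_n(a)$ with $k\ge0$. For $a=a_{bj}$,
$$\omega\big(\ell_n(a)-\ell_n^+(a)\big)\ge\min_{k\ge1}\big(Q^{k-1}\lambda^2-k\lambda\big)\ge\lambda^2-\lambda>0.$$

Replace every $\ell_n$ by $\ell_n^+$ in the formula for $z$. This gives $z^{(n)}\in W_E(\mathcal O_C)^{N+1}$ with $\omega(F(z^{(n)}))\ge\lambda^2-\lambda$. Consequently:

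- For fixed $k$, the $k$-th Teichmüller coefficient of each entry of $F(z^{(n)})$ has $v_n$-valuation at least $\lambda^2-(k+1)\lambda$. This tends to infinity with $n$.
- Some coordinate of $z^{(n)}$ has zeroth Teichmüller coefficient of $v_n$-valuation at most $m$.

Choose a nonprincipal ultrafilter on $\mathbb N$. In the perfect ring $R=\prod_n\mathcal O_C$, the set
$$\mathfrak p=\{(x_n):\lim v_n(x_n)=\infty\}$$
is a prime ideal. Let $\kappa$ be an algebraic closure of the fraction field of $R/\mathfrak p$. The family $(z^{(n)})$ lies in $W_E(R)^{N+1}$. By the two properties above, its image in $W_E(\kappa)^{N+1}$ satisfies $F=0$ and has a unit coordinate.

For fixed $k$, the existence of such a solution modulo $\pi^k$ is expressed by finitely many polynomial equations and inequations over $\mathbb F_q$. The unknowns are suitable $p$-power roots of the Teichmüller coefficients. By the Nullstellensatz, there is also such a solution in
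$$W_E(\overline{\mathbb F}_q)/\pi^k=\mathcal O_{E^{\rm nr}}/\pi^k.$$

Greenberg's theorem [Gr] says that a scheme of finite type over a henselian discrete valuation ring of characteristic zero has an integral point if it has a point modulo every power of the maximal ideal. Hence $Y(E^{\rm nr})\ne\emptyset$. ∎

*Proof of Theorem A.* By Chow's lemma and resolution, we may assume that the variety $V$ is projective.

First let $V$ be defined over a finite extension $E$ of $\mathbb Q_p$. We show that $V(E^{\rm nr})\neq\emptyset$. Apply Proposition 5.1 to $W=V\times\mathbb P^1\to\mathbb P^1$, taking for $\phi$ a constant section. Fix an embedding
$$\overline{W^{[d]}}\subset\mathbb P^N\times\mathbb P^1\times\mathbb P^d.$$
Let $m\geq1$ be a bound for the degree in $\mathbb P^N$ of a good curve. This curve remains good, with the same degree, over every $E_n$.

Let $D_0\in\mathbb P^d(E)$ be a sum of $d$ distinct rational points. The fibre $Y\subset\mathbb P^N$ over $(0,D_0)$ is isomorphic to $V^d$. Apply Corollary 4.3 over $E_n$, with $a=1$, to the constant morphism with value $(0,D_0)$. It gives a morphism $X_n\to Y$ of degree at most $m$, for every $n$. By Proposition 6.1, $Y(E^{\rm nr})\ne\emptyset$, so $V(E^{\rm nr})\ne\emptyset$.

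Every variety over $\mathbb Q_p^{\rm nr}$ descends to a finite unramified extension of $\mathbb Q_p$. So the theorem holds for $K=\mathbb Q_p^{\rm nr}$.

Now let $K$ be general, with residue field $k$. By Greenberg's theorem, we may assume that $K$ is complete. It is then finite over $W(k)[1/p]$. By Weil restriction, we may assume that $K=W(k)[1/p]$.

Spread out $V$ and a very free curve on $V_{\overline K}$. This exhibits $V$ as the fibre over a $K$-point of a smooth projective family $\mathcal V\to S$, where $S$ is of finite type over $\mathbb Q$ and all fibres are rationally connected. Surjectivity of $\mathcal V\to S$ on rational points is a first-order property of a field of characteristic zero. We have just proved it for $\mathbb Q_p^{\rm nr}$.

By the Ax–Kochen–Ershov theorem [vdD, §7], henselian fields of characteristic zero with value group $\mathbb Z$, uniformizer $p$, and elementarily equivalent perfect residue fields are elementarily equivalent. This applies to $\mathbb Q_p^{\rm nr}$ and $W(k)[1/p]$. Hence $V(K)\ne\emptyset$. ∎
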